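\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathcal D}\newcommand{\M}{\mathcal M}\newcommand{\U}{\mathcal U}
\newcommand{\cR}{\mathcal R}\newcommand{\cK}{\mathcal K}\newcommand{\E}{\mathcal E}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\sect}[1]{\vspace{5mm}\centerline{\bf #1}\vspace{4mm}}
\newcommand{\st}[1]{\medskip\textbf{#1.}}
\begin{document}

\begin{center}
\textbf{SZEG\H O CONSTANTS OF TOEPLITZ OPERATORS AND THE DETERMINANT CONJECTURE OVER ORDERED GROUPS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small Toeplitz operators with polynomial matrix symbols are studied over an arbitrary, not necessarily commutative, ordered group. An index theorem is proved for such symbols. It is used to show that the Fuglede--Kadison determinant of the symbol is at least the modulus of the lowest coefficient of its Dieudonn\'e determinant. It follows that L\"uck's determinant conjecture holds for all bi-orderable groups, including Thompson's group $F$.}

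\sect{\S 1. Introduction}

Two numbers govern a Toeplitz operator on the circle. The winding number of the symbol gives the Fredholm index (Gohberg--Krein), and the geometric mean gives the infimum of the Toeplitz form (Szeg\H o). Jensen's formula ties them together. If $A$ is a square matrix of Laurent polynomials and $cz^d$ is the lowest term of $\det A\ne0$, then
$$
\int_{\mathbb T}\log|\det A|=\log|c|+\int_0^1\bigl(-{\rm Ind}\,T_{A(s\,\cdot)}-d\bigr)\frac{ds}{s},
$$
and the last integrand is nonnegative because it counts zeros. This paper carries the formula and its positivity over to noncommutative ordered groups.

In what follows $X$ is a countable group with identity $e$ and a linear order invariant under left and right multiplication, and $X_+=\{g:g\ge e\}$. We write $\M$ for the von Neumann algebra of $X$ and $\tau$ for its trace. For $A\in M_n(\M)$ the Toeplitz operator $T_A$ is the compression of $A$ to $\ell^2(X_+)^n$, and
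$$
\Delta(A)=\exp\,(\tau\otimes{\rm Tr})(\log|A|)
$$
is the Fuglede--Kadison determinant. For $A\ge0$ it plays the part of Szeg\H o's constant of $T_A$ \cite{Arv,BL}.

Toeplitz operators over abelian ordered groups were introduced by Murphy \cite{Mur}, and the Gohberg--Krein theorem on $H^p$ over such groups is due to Mirotin \cite{Mir} (see also \cite{Mir2}). There the index is found by factoring out a character and counting the cokernel of a shift. Hardy spaces over noncommutative ordered groups belong to Arveson's theory \cite{Arv}; for the Riesz projection see \cite{GPX,Long}. That theory bounds $\Delta(A)$ from below when the matrix of lowest coefficients of $A$ is nonsingular, which covers scalar polynomials. In general the lowest terms cancel, possibly infinitely often, and there is no polynomial determinant to fall back on.

The missing lower bound contains a well-known problem. L\"uck's \emph{determinant conjecture} \cite[Conjecture 13.2]{Luck} asserts that every matrix over an integral group ring has determinant at least $1$, the kernel being disregarded. It was proved by Schick \cite{Sch} for a class containing the residually amenable groups and by Elek and Szab\'o \cite{ES} for sofic groups. These proofs use finite approximations of the group. To our knowledge no such approximations are available for a general ordered group, or for Thompson's group $F$.

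We prove that every injective $A\in M_n(\C X)$ satisfies
$$
\Delta(A)\ge|c(\det A)|,
$$
where $c(\det A)$ is the lowest coefficient of the Dieudonn\'e determinant, and that this coefficient is a nonzero integer if $A$ has integer coefficients (Theorem 4). Thus the determinant conjecture holds for every bi-orderable group (Corollary 1). The difference $\log\Delta(A)-\log|c(\det A)|$ is a finite sum of contributions of the convex jumps of $X$ (Theorem 1). Individual contributions may be negative. An index theorem (Theorem 2) shows that their sum over each conjugacy class of jumps is nonnegative (Theorem 3).

We rely on the Atiyah conjecture for locally indicable groups, proved by Jaikin-Zapirain and L\'opez-\'Alvarez \cite{JL}. The use of operators on series with well-ordered support goes back to Dubrovin (see \cite{Gr}). The closest earlier result of which we know is Kielak's theorem \cite{Kie} that the Newton polytope of a Dieudonn\'e determinant over a twisted Laurent polynomial ring is a genuine polytope. Two-sided invariance of the order is essential to our argument, and groups with only a one-sided order are not covered.

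\sect{\S 2. Rational symbols and their defects}

For a subgroup $Y\subset X$ let $\C((Y))$ be the Malcev--Neumann division ring of series with well-ordered support \cite{Neu}. The lowest term of a series $r\ne0$ is written $c(r)v(r)$, with $c(r)\in\C^\times$ and $v(r)\in Y$. The map $c$ is a homomorphism. Put $\D_0(Y)=\C Y$, and let $\D_{k+1}(Y)$ be the ring generated by $\D_k(Y)$ and the inverses of its nonzero elements. The union $\D(Y)$ is a division ring, and we write $\D=\D(X)$. By $\det A$ we mean any representative of the Dieudonn\'e determinant. Every homomorphism from $GL_n$ of one of our division rings to an abelian group factors through $\det$.

Let $\U(Y)$ be the algebra of operators affiliated with the von Neumann algebra of $Y$. We use two known facts.

(I) \emph{The inclusion $\C X\subset\U(X)$ extends to an embedding of $\D$, which maps $\D(Y)$ into $\U(Y)$.} Indeed, $X$ is locally indicable, so the division closure of $\C X$ in $\U(X)$ is a Hughes-free division ring \cite{JL}. The ring $\D$ is also Hughes-free, and such a ring is unique \cite{Hug}. In particular, $A\in M_n(\C X)$ is injective on $\ell^2(X)^n$ exactly when it is invertible over $\D$.

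(II) \emph{The elements $a\in\U(X)$ with $\tau(\log^+|a|)<\infty$ form an algebra $\M^\Delta$. On square matrices over it $\Delta$ is multiplicative, and for a block triangular matrix it is the product over the diagonal blocks. If $\Delta(a)>0$, then $a^{-1}$ has entries in $\M^\Delta$. Finally, $\log\Delta(1-za)=\int\log|1-z\lambda|\,dm_a(\lambda)$ for a finite positive measure $m_a$ with $\int\log^+|\lambda|\,dm_a<\infty$} \cite{HS}.

The convex subgroups of $X$ form a chain (see \cite{Fu} for the facts in this paragraph). We call a convex subgroup $C$ a \emph{jump} if it has a largest proper convex subgroup $C'$. Every $g\ne e$ lies in $C\setminus C'$ for exactly one jump. The group $Q=C/C'$ is an ordered subgroup of $\mathbb R$, and its order automorphisms are multiplications by positive numbers. The restrictions of a series in $\C((C))$ to the cosets of $C'$ are its \emph{homogeneous components}; their \emph{degrees} lie in $Q$. For any finite set of positive elements of $Q$ there is a homomorphism $\psi:Q\to\Q$ positive on that set. A statement holds for \emph{fine} $\psi$ if it holds for all $\psi$ positive on some such set.

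For any convex $C$ the set $X/C$ is linearly ordered, and $wx$ is nondecreasing in $w\in X$ and strictly increasing in $x\in X/C$. Passing to monotone subsequences gives the following property.

\smallskip
(W) \emph{If $W\subset X$ and $S\subset X/C$ are well ordered, then $WS$ is well ordered, and each $y$ lies in $Wx$ for only finitely many $x\in S$.}
\smallskip

We also recall that the monoid $W^*$ generated by the positive elements of a well-ordered set $W$ is well ordered \cite{Neu}.

\st{Definition 1} For $r\in\D^\times$ and convex $C$ put $r_C=(v(r)^{-1}r)|_C$. A jump $C$ is \emph{active} for $r$ if $r_C\ne r_{C'}$.

\st{Lemma 1} 1) \emph{If $r\in\D_k(X)$ and $C$ is convex, then $r|_{gC}\in g\D_k(C)$ for all $g$.}

2) \emph{Every $r\in\D^\times$ has finitely many active jumps.}

Proof. 1) We use induction on $k$, for all $C$ at once. We have
$$
(rs)|_{gC}=\sum_{hC}r|_{gCh^{-1}}\,s|_{hC},\eqno(2.1)
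$$
a finite sum by (W), and $gCh^{-1}$ is a coset of the convex subgroup $hCh^{-1}$. So the assertion passes to products. Let $r\in\D_k(X)$, $v(r)=e$ and $s=r^{-1}$. In (2.1) only cosets $hC\le gC$ occur, and the coefficient of $s|_{gC}$ is the nonzero element $r|_{gCg^{-1}}$ of $\D_k(gCg^{-1})$. Transfinite induction along the support of $s$ gives $s|_{gC}\in g\D_{k+1}(C)$.

2) The support of $v(r)^{-1}r$ is a well-ordered subset of $X_+$, so there is no infinite decreasing sequence of active jumps. Suppose that $C$ is the union of an infinite increasing sequence of them. By 1), $r_C\in\D(Y)$ for a finitely generated $Y\subset C$. Then $Y$ lies in one member of the sequence, and the later members are not active, a contradiction.

\st{Lemma 2} \emph{Let $Y\subset X$, let $\psi:Y\to\Z$ be a homomorphism and let $\psi(t)=1$. Let $F=F_0+\dots+F_d$ be a square matrix, where $F_i$ has entries in $\M^\Delta\cap\U(\ker\psi)t^i$. If $\Delta(F_0)>0$, then $\Delta(F)\ge\Delta(F_0)$.}

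Proof. Put $F(z)=\sum z^iF_i$. For $|z|=1$ the character $z^\psi$ induces a trace-preserving automorphism, so $\Delta(F(z))=\Delta(F)$. Also $\Delta(F(z))=\Delta(F_0)\Delta(1-za)$, where $a$ is the companion matrix of $F_0^{-1}F(z)$. The mean of $\log|1-z\lambda|$ over the unit circle is nonnegative, and (II) completes the proof.

\st{Theorem 1} \emph{Every $r\in\D^\times$ belongs to $\M^\Delta$ and has $\Delta(r)>0$. Moreover,}
$$
\log\Delta(r)=\log|c(r)|+\sum_{C}\mu_C(r),\qquad \mu_C(r):=\log\frac{\Delta(r_C)}{\Delta(r_{C'})},\eqno(2.2)
$$
\emph{where $C$ runs over the jumps and only finitely many terms are nonzero.}

Proof. Fix a jump $C$. We first show that every $r\in\D_k(C)$ has the form $\alpha(1-N)^{-1}\beta$, where the entries of the row $\alpha$, the square matrix $N$ and the column $\beta$ are finite sums of elements of $\D_k(C')g$, $g\in C$, and $N$ has only positive degrees. Replacing $(\alpha,N,\beta)$ by $(\alpha g,g^{-1}Ng,g^{-1}\beta)$ shifts the degrees of $\alpha$ and $\beta$ in opposite directions. The usual block constructions therefore show that such elements form a ring.

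Suppose that the lowest component $r_0$ of such an element has degree $0$. Make the degrees of $\beta$ nonnegative and write $(1-N)^{-1}=1+\dots+N^{j-1}+N^j(1-N)^{-1}$. Since $Q$ is archimedean, $\alpha N^j$ has positive degrees for large $j$. Hence, with new $\alpha,N,\beta$,
$$
r=r_0+\alpha(1-N)^{-1}\beta,\eqno(2.3)
$$
where $\alpha$ and $N$ have positive degrees and $\beta$ has nonnegative degrees. Then
$$
r^{-1}=r_0^{-1}-r_0^{-1}\alpha(1-N+\beta r_0^{-1}\alpha)^{-1}\beta r_0^{-1}
$$
has the required form with $k+1$ in place of $k$. This proves the claim by induction.

Now assume that $\D_k(X)\subset\M^\Delta$, which is true for $k=0$. We show that $\Delta(r)>0$ for nonzero $r\in\D_k(X)$; by (II) this gives $\D_{k+1}(X)\subset\M^\Delta$. We may take $v(r)=e$, and we use induction on the number of active jumps. If there are none, $r$ is a scalar. Otherwise let $C$ be the largest one. Then $r\in\D_k(C)$ by Lemma 1, and (2.3) holds with $r_0=r_{C'}$, which has fewer active jumps. Lemma 2, with a multiple of a fine $\psi$, gives $\Delta(1-N)\ge1$ and
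$$
\Delta(1-N)\Delta(r)=\Delta\begin{pmatrix}1-N&-\beta\\ \alpha&r_0\end{pmatrix}\ge\Delta(r_0)>0 .
$$
Finally, the sum in (2.2) telescopes by Lemma 1.

\medskip
We call $\mu_C(r)$ the \emph{defect} of $r$ at $C$. By Theorem 1, $\Delta$ is a homomorphism on $GL_n(\D)$, so $\Delta(A)=\Delta(\det A)$.

\sect{\S 3. The index theorem}

In this section $C$ is a convex subgroup, $H$ is a subgroup that contains and normalizes $C$, and $K=\D(C)$. For $r\in\D^\times$ and $g\in X$ put
$$
r[g]=g^{-1}\,r_{gCg^{-1}}\,g\in K^\times .
$$
We fix a ring $O$ with $\C C\subset O\subsetneq K$ and the following properties.

(O1) $h^{-1}Oh=O$ for $h\in H$.

(O2) Every right ideal of $O$ is principal, $K$ is the right ring of fractions of $O$, and $O/fO$ has finite length $l(f)$ for $f\ne0$.

(O3) For each $r\in\D^\times$, the element $r[g]$ is a unit of $O$ for all $g$ outside finitely many cosets $gH$.

Such rings are constructed in \S 4. The function $l$ extends to an $H$-invariant homomorphism $K^\times\to\Z$. For a nonsingular matrix $B$ over $O$ the length of the cokernel is $l(\det B)$. By (O2), a nonzero row $(\gamma,\gamma')$ over $O$ can be brought by a matrix in $GL_2(O)$ to the form $(\gamma'',0)$ with $\gamma''O=\gamma O+\gamma'O$.

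\st{Definition 2} The \emph{index} of $r\in\D^\times$ is $\ind r=\sum_{gH\in X/H}l(r[g])$.

\medskip
We shall identify $\ind\det A$ with the size of a cokernel. Put $\Omega=X/C$. The group $H/C$ acts on $\Omega$ on the right, freely and preserving the order. For $x=gC$ put $V_x=gK$ and $\Lambda_x=gO$. Let $V$ (respectively $\Lambda$) consist of the series in $\C((X))$ whose restriction to each coset $x$ lies in $V_x$ (respectively $\Lambda_x$). Then $V$ is a right vector space over the division ring $\cK=V\cap\C((H))$, and $\Lambda$ is a right module over $\cR=\Lambda\cap\C((H))$. If $f\in\cK^\times$ has lowest nonzero restriction $h\gamma$, where $h\in H$ and $\gamma\in K$, put $\nu(f)=l(\gamma)$. This is a homomorphism.

\st{Definition 3} An \emph{operator} is a family of right $K$-linear maps $a_{yx}:V_x\to V_y$ $(x,y\in\Omega)$, compatible with right multiplication by $H$, for which there is a well-ordered set $W\subset X$ with $a_{yx}=0$ unless $y\in Wx$. We say that $W$ \emph{controls} $a$. The operator is \emph{integral} if $a_{yx}\Lambda_x\subset\Lambda_y$ for all $x,y$. It is \emph{triangular} if $a_{yx}=0$ for $y<x$ and all $a_{xx}$ are nonzero.

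\medskip
By (W), operators form a ring of $\cK$-linear maps of $V$. Let $\E$ be the subring of integral operators. Let $\Sigma$ be the semigroup of integral triangular operators $a$ whose diagonal entries are units of $O$ outside finitely many $H$-orbits, and put
$$
\deg a=\sum_{x\in\Omega/H}l(a_{xx}),\qquad a\in\Sigma .
$$
The same definitions apply to any $H$-invariant subset of $\Omega$. By Lemma 1, left multiplication by $r\in\D^\times$ is an operator. The operator $v(r)^{-1}r$ is triangular, and its diagonal entry at $gC$ is $r[g]$ in the basis $g$. Clearly $\C X\subset\E$.

We shall need division with remainder. Let $\alpha$ be integral, triangular and controlled by $W$, and let $\xi\in\Lambda$ have support $S\subset\Omega$. Run through the well-ordered set $W^*S$, and at the point $z$ form the finite sum $\zeta=\xi_z-\sum_{z'<z}\alpha_{zz'}\eta_{z'}$. Put $(\eta_z,\xi'_z)=(\alpha_{zz}^{-1}\zeta,0)$ if $\zeta\in\alpha_{zz}\Lambda_z$, and $(\eta_z,\xi'_z)=(0,\zeta)$ otherwise. Then $\xi=\alpha\eta+\xi'$.

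This procedure commutes with right multiplication by $H$ and by units of $O$. Applying it to the columns of $\rho\in\E$, we obtain $q,\rho'\in\E$ with
$$
\rho=\alpha q+\rho',\qquad \rho'_{zx}\Lambda_x\not\subset\alpha_{zz}\Lambda_z\ \text{ whenever }\rho'_{zx}\ne0 .\eqno(3.1)
$$
No column of $q$ or $\rho'$ begins earlier than the corresponding column of $\rho$. The same recursion shows that every triangular operator has a triangular inverse, and that the inverse of an integral one with unit diagonal is integral.

\st{Lemma 3} \emph{Every right ideal of $\cR$ is principal. A nonsingular matrix $B$ over $\cR$ can be made triangular by permuting columns, adding right multiples of one column to another, multiplying columns by elements of $H$, and applying matrices from $GL_2(O)$ to pairs of columns. In particular, $\nu(\det B)\ge0$.}

Proof. Consider a row $(f_1,f_2)$ with $f_1\ne0$. We may assume that $f_1$ begins on the coset $C$, with an element $\gamma\in O$. Left multiplication by $f_1$ is integral and triangular on the orbit $H/C$, so we may replace $f_2$ by its remainder. If this is nonzero, multiply it by an element of $H$ so that it also begins on $C$, with an element $\gamma'$. Then $\gamma'\notin\gamma O$. A matrix taking $(\gamma,\gamma')$ to $(\gamma'',0)$ strictly decreases $\nu(f_1)$. Thus after finitely many steps the row becomes $(f,0)$. This gives the triangular form, and it shows that an element of least $\nu$ in a right ideal generates it. None of the operations changes $\nu\circ\det$.

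\medskip
It follows that $\nu\circ\det$ vanishes on $GL_n(\cR)$. A proper inclusion $f\cR\subset f_1\cR$ forces $\nu(f_1)<\nu(f)$. So the $\cR$-modules of finite length are exactly the cokernels of nonsingular matrices, and
$$
L({\rm coker}\,B)=\nu(\det B)
$$
is a well-defined nonnegative function on them, additive on exact sequences.

\st{Lemma 4} \emph{If $\lambda\in\Sigma$, then $\Lambda/\lambda\Lambda$ has finite length and $L(\Lambda/\lambda\Lambda)=\deg\lambda$.}

Proof. Let $\Omega=S\sqcup S'$ be an $H$-invariant partition. The Schur complement
$$
\lambda'=\lambda_{SS}-\lambda_{SS'}\lambda_{S'S'}^{-1}\lambda_{S'S}
$$
is triangular and has the same diagonal as $\lambda_{SS}$, because $\lambda_{S'S}$ strictly increases the position. Take for $S$ the union of the $k$ orbits on which the diagonal is not a unit. Then $\lambda_{S'S'}^{-1}$ is integral, so $\Lambda/\lambda\Lambda$ is the cokernel of $\lambda'$, a $k\times k$ matrix over $\cR$. Compute $\det\lambda'$ over $\cK$ by taking Schur complements, one orbit at a time. The pivot on the orbit of $x$ has $\nu$ equal to $l(\lambda_{xx})$, and the lemma follows.

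\medskip
The next lemma is the main step. It shows that denominators from $\Sigma$ can be moved to the right, although $\Omega$ may have infinitely many orbits.

\st{Lemma 5} \emph{For any $\lambda\in\Sigma$ and $b\in\E$ there is $\kappa\in\Sigma$ with $b\kappa\in\lambda\E$.}

Proof. Consider the matrices $\left(\begin{smallmatrix}\alpha&\rho\\ \sigma&\kappa\end{smallmatrix}\right)$ obtained from $\left(\begin{smallmatrix}\lambda&b\\0&1\end{smallmatrix}\right)$ by right multiplication by a matrix over $\E$, in which $\alpha,\kappa\in\Sigma$ and the following holds for some $g\in X$:

\smallskip
$(*)$\ \ $\rho_{zx}\ne0$ only if $z\ge gx$; \ $\sigma_{xz}\ne0$ only if $z\le gx$; \ and for each $x$ at least one of $\rho_{gx,x}$, $\sigma_{x,gx}$ is zero.
\smallskip

\noindent The initial matrix is of this kind. Choose such a matrix with the least $\deg\alpha$. Since $\rho-b\kappa\in\lambda\E$, it suffices to make $\rho$ zero.

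Divide $\rho$ by $\alpha$ as in (3.1), and replace $(\rho,\kappa)$ by $(\rho',\kappa-\sigma q)$. By $(*)$, the entry $(\sigma q)_{x'x}$ vanishes unless $x'>x$. So $\kappa$ stays in $\Sigma$, and $(*)$ persists. Suppose that the new $\rho$ is not zero.

By $(*)$, $\rho$ is controlled by a well-ordered set of elements $\ge g$. Let $g'$ be the least element of this set such that $\rho_{g'x,x}\ne0$ for some $x$. Then $(*)$ holds with $g'$ in place of $g$: if $\sigma_{x,g'x}\ne0$, then $g'x=gx$, and so $\rho_{g'x,x}=0$. Fix $x$ and $z=g'x$ with $\rho_{zx}\ne0$, so that $\sigma_{xz}=0$.

Choose an $O$-linear automorphism $u=(u_{ij})$ of $\Lambda_z\oplus\Lambda_x$ with $(\alpha_{zz},\rho_{zx})u=(\gamma,0)$. Here $u_{22}\ne0$, because $\alpha_{zz}$ is injective. Apply $u$ to column $z$ of the first block and column $x$ of the second, and apply its translates to the pairs $(zh,xh)$, $h\in H$. This is right multiplication by a matrix over $\E$, whose entries are controlled by $\{e,g',g'^{-1}\}$.

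The upper halves of both old columns are supported in $\{y\ge z\}$, and their lower halves in $\{y\ge x\}$. The same is therefore true of the new columns. The new entries are
$$
\alpha_{zz}=\gamma,\qquad \rho_{zx}=0,\qquad \kappa_{xx}=(\text{old }\kappa_{xx})\,u_{22}\ne0 .
$$
Hence $\alpha,\kappa\in\Sigma$ and $(*)$ still holds. But by (3.1), $\gamma\Lambda_z$ properly contains the image of the old $\alpha_{zz}$. So $\deg\alpha$ has decreased, a contradiction.

\st{Theorem 2} \emph{Let $A\in M_n(\C X)$ be injective. Then the $\cR$-module $\Lambda^n/A\Lambda^n$ has finite length, and}
$$
L(\Lambda^n/A\Lambda^n)=\ind\det A .
$$
\emph{In particular, $\ind\det A\ge0$.}

Proof. By Lemma 5 the operators $b\kappa^{-1}$, where $b\in\E$ and $\kappa\in\Sigma$, form a ring. It contains $\C X$. Suppose that it contains $r\in\D^\times$, say $r\kappa\in\E$. By (O3), $\lambda=v(r)^{-1}r\kappa$ belongs to $\Sigma$, so $r^{-1}=\kappa\lambda^{-1}v(r)^{-1}$ lies in the ring too. Hence the ring contains $\D$, and every $r\in\D^\times$ has the form
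$$
r=v(r)\lambda\kappa^{-1},\qquad \lambda,\kappa\in\Sigma,\qquad \deg\lambda-\deg\kappa=\ind r .\eqno(3.2)
$$

Consider the $\cR$-linear automorphisms $B$ of $V^n$ for which $\Lambda'=\Lambda^n\cap B\Lambda^n$ has finite colength in both $\Lambda^n$ and $B\Lambda^n$. They form a group, on which
$$
\chi(B)=L(\Lambda^n/\Lambda')-L(B\Lambda^n/\Lambda')
$$
is a homomorphism. By (3.2) and Lemma 4 this group contains ${\rm diag}(r,1,\dots,1)$ for all $r\in\D^\times$, and $\chi$ takes the value $\ind r$ there. It also contains $GL_n(\Z)$. These matrices generate $GL_n(\D)$, so $\chi=\ind\circ\det$ on $GL_n(\D)$. It remains to note that $A\Lambda^n\subset\Lambda^n$.

\medskip
REMARK 1. Let $X=C=H=\Z$, and let $O$ consist of the rational functions without poles in $0<|z|<s$. Then $\ind\det A$ is the number of zeros of $\det A$ in this punctured disc. For almost all $s$ it equals the integrand $-{\rm Ind}\,T_{A(s\,\cdot)}-d$ from \S 1.

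\sect{\S 4. Positivity of the defects}

Now let $C$ be a jump with normalizer $G$, and let $K=\D(C)$. For $g\in G$ the conjugation $x\mapsto x^g=g^{-1}xg$ multiplies degrees by a number $\theta(g)>0$. Put $H=\ker\theta$. For a subgroup $B\subset Q$ let $R_B$ be the ring of finite sums of homogeneous elements of $K$ with degrees in $B$. It is a crossed product of $\D(C')$ with $B$, and $R=R_Q$ is an Ore domain with field of fractions $K$. Unitary characters of $Q$ act on $R$ and $K$ by automorphisms that preserve $\Delta$; we call this \emph{twisting}.

For $x\in K^\times$ with lowest component $x_0$ put $\mu(x)=\log\Delta(x)-\log\Delta(x_0)$. For nonzero $f\in R$ let $\delta(f)\in Q$ be its highest degree minus its lowest degree. Both $\mu$ and $\delta$ give homomorphisms on $K^\times$, and
$$
\mu(r[g])=\mu_{gCg^{-1}}(r),\qquad r[g\gamma]=r[g]^\gamma\quad(g\in X,\ \gamma\in G).\eqno(4.1)
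$$
Our aim is to recover $\mu$ from lengths $l$ to which Theorem 2 applies. If $Q$ is cyclic, then $R$ is Euclidean and $H=G$, and this is easy. The preparations below deal with general $Q$.

By a \emph{module} over $R$ we mean a finitely presented torsion right module. Each one is induced from a Noetherian ring $R_B$ with $B$ finitely generated, and $R$ is free over $R_B$. So modules form an abelian category, and submodules and subquotients are taken in it.

For a nonzero homomorphism $\psi:Q\to\Q$ let $E_\psi$ be the field of fractions of $R_{\ker\psi}$. Let $R^\psi$ be the Ore localization of $R$ at $R_{\ker\psi}\setminus\{0\}$. The functor $M\mapsto M^\psi=M\otimes_RR^\psi$ is exact. The ring $R^\psi$ is an increasing union of skew Laurent polynomial rings $R^\psi_j=E_\psi[t_j^{\pm1}]$, $t_j\in C$. These are Euclidean. Hence a homomorphism on $K^\times$ that is trivial on the units of $R^\psi_j$ defines an additive function on its finite-dimensional modules, through the determinant of a presentation matrix.

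\st{Lemma 6} \emph{There are additive functions $\mu,\delta\ge0$ on modules with $\mu(R/fR)=\mu(f)$ and $\delta(R/fR)=\delta(f)$. Both are invariant under twisting. Conjugation by $g\in G$ preserves $\mu$ and multiplies $\delta$ by $\theta(g)$. If $\delta(M)=0$, then $\mu(M)=0$. Both vanish if $M^\psi=0$ for all $\psi$.}

Proof. For nonzero $f\in R^\psi$ let $f_\psi$ be its part of lowest $\psi$-degree. Put $\mu_\psi(f)=\log\Delta(f)-\log\Delta(f_\psi)$, and let $\delta_\psi(f)$ be the highest $\psi$-degree minus the lowest. These are nonnegative (Lemma 2), and they define additive functions $\mu_\psi(M)$, $\delta_\psi(M)\ge0$ of $M^\psi$.

A finitely generated $R_B$-module has a finite free resolution \cite[Chapters 7 and 12]{MR}. For a torsion module this resolution becomes exact over $K$; let $x\in K^\times$ represent its Reidemeister torsion, normalized so that $R/fR$ gives $f$. Diagonalizing the resolution over $R^\psi_j$ shows that $\mu_\psi(M)=\mu_\psi(x)$ and $\delta_\psi(M)=\delta_\psi(x)$ for all $\psi$. For fine $\psi$ these numbers equal $\mu(x)$ and $\psi(\delta(x))$. So $\mu(M)=\mu(x)$ and $\delta(M)=\delta(x)$ are well defined, additive and nonnegative, and they transform as stated. If $\delta(M)=0$, then $M^\psi=0$ for fine $\psi$, whence $\mu(M)=0$.

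\medskip
Fix a nonzero $\phi:Q\to\Q$. Call a module \emph{$\phi$-finite} if it is induced from an $R_B$-module that is finitely generated over $R_{B\cap\ker\phi}$, where $B$ is finitely generated and $\phi(B)\ne0$. This property survives enlarging $B$, passing to subquotients, twisting, and conjugation by $H$. If $\phi$ is injective on the set of degrees of $f$, then $R/fR$ is $\phi$-finite, because the extreme $\phi$-parts of $f$ are units.

\st{Lemma 7} 1) \emph{If $M_1^\phi\cong M_2^\phi$, then $M_1$ and $M_2$ have a common subquotient with this same localization.}

2) \emph{For $\phi$-finite $M$, the numbers $\mu(M)$ and $\delta(M)$ depend only on $M^\phi$.}

Proof. 1) The graph of the isomorphism is the localization of a submodule of $M_1\oplus M_2$. Apply Goursat's lemma to this submodule.

2) By 1) and Lemma 6 it suffices to show that $M^\phi=0$ implies $M^\psi=0$ for all $\psi$. Let $B\cong\Z^k$ and $B_0=B\cap\ker\phi$, and let $m_1,\dots,m_d$ generate the $R_B$-module over $R_{B_0}$. Each $m_i$ is annihilated by a nonzero element of $R_{B_0}$; for $k=1$ this means $M=0$. Let $k\ge2$. The products of the $m_i$ with homogeneous elements whose degrees have word length at most $n$ in $B$ lie in the span of the analogous products with degrees of length $O(n)$ in $B_0$. Because of the annihilators, this span has dimension $O(n^{k-2})$ over $\D(C')$. But $B\cap\ker\psi$ has rank at least $k-1$. So each $m_i$ is annihilated by a nonzero element of $R_{\ker\psi}$, and $M^\psi=0$.

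\st{Lemma 8} \emph{Let $S$ be a simple $R^\phi_j$-module of dimension $m$ over $E_\phi$, and let $j'\ge j$. The composition factors of $S\otimes R^\phi_{j'}$ are twists of one another. The restriction of each of them to $R^\phi_j$ has only $C$-conjugates of $S$ as composition factors. At most $m$ of them, counted with multiplicity, are $H$-conjugate to a given one.}

Proof. The ring $R^\phi_{j'}$ is a crossed product of $R^\phi_j$ with a finite cyclic group, of order $N$ say. The restriction of $S\otimes R^\phi_{j'}$ is a sum of $C$-conjugates of $S$, each of which induces the same module as $S$. Let $S'$ be a composition factor whose restriction has length $u$, so that $\dim S'=um$. Inducing this restriction gives $\bigoplus_{\zeta^N=1}S'_\zeta$, where $S'_\zeta$ is the twist by $t_{j'}\mapsto\zeta t_{j'}$. Thus in the Grothendieck group
$$
u\,[S\otimes R^\phi_{j'}]=\sum_{\zeta^N=1}[S'_\zeta].\eqno(4.2)
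$$

For a Laurent polynomial $f$ in $t_{j'}$ with lowest and highest terms $f_-$ and $f_+$, consider $c(f_-)/c(f_+)$. This is multiplicative in $f$, trivial on units and invariant under $H$. It therefore defines an $H$-invariant of modules, which twisting multiplies by $\zeta^{\pm\dim}$. Hence $S'_\zeta$ can be $H$-conjugate to $S'$ only if $\zeta^{um}=1$. Now (4.2) gives the bound $um/u=m$.

\medskip
Call a module $M$ \emph{pure of slope $s\ge0$} if $\mu(M')=s\,\delta(M')$ for all its submodules, and hence for all its subquotients. Suppose that $M$ is $\phi$-finite and $M^\phi\cong S\otimes R^\phi$, with $S$ simple over $R^\phi_j$. By Lemmas 6--8, the pair $(\mu,\delta)$ of any submodule of $M$ is a multiple of that of $M$, so $M$ is pure. In this situation we assign $\mu(M)$ and the slope of $M$ to $S$. If $\mu(S)>0$, then all composition factors of $S\otimes R^\phi_{j'}$ have positive $\mu$ and the same slope as $S$.

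\st{Lemma 9} \emph{For nonzero $f\in R$ the module $R/fR$ has a finite filtration with pure factors. For $s>0$, the sum $\mu^s(f)$ of $\mu$ over the factors of slope $s$ does not depend on the filtration. It is positive if $R/fR$ has a pure subquotient of slope $s$ with positive $\mu$. The function $\mu^s$ extends to a homomorphism on $K^\times$, and}
$$
\mu(x)=\sum_{s>0}\mu^s(x)\quad\text{\emph{(a finite sum)}},\qquad \mu^s(x^g)=\mu^{s\theta(g)}(x).\eqno(4.3)
$$

Proof. Take $\phi$ injective on the degrees of $f$ and $j$ with $f\in R^\phi_j$. Lift a composition series of $R^\phi_j/fR^\phi_j$ to a filtration of $R/fR$. Its factors are pure by the preceding paragraph. A module that is pure of two different slopes has $\mu=\delta=0$. The remaining assertions follow from the Schreier refinement theorem and Lemma 6.

\st{Theorem 3} \emph{Let $A\in M_n(\C X)$ be injective and let $C$ be a jump. Then}
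$$
\sum_{C_1\text{ conjugate to }C}\mu_{C_1}(\det A)\ \ge\ 0 .
$$

Proof. Put $r=\det A$. Let $g_iCg_i^{-1}$ be the finitely many distinct conjugates of $C$ that are active for $r$, and write $x=\prod r[g_i]=f_1f_2^{-1}$ with $f_1,f_2\in R$. By (4.1) the sum in question is $\mu(x)$. Suppose that it is negative. By (4.3) there is $s>0$ with
$$
\sum_{g\in G/H}\mu^s(x^g)<0 .
$$
Let $G_1$ be a set of representatives of the finitely many cosets with $\mu^s(f_1^gf_2^g)>0$, and put $F_i=\prod_{g\in G_1}f_i^g$. Then $\mu^s(F_1)<\mu^s(F_2)$.

Choose $\phi$ injective on the degrees of $F_1$ and of $F_2$, and choose $j_0$ with $F_1,F_2\in R^\phi_{j_0}$. The group $H$ preserves each ring $R^\phi_j$. Given an $H$-conjugacy class $\mathfrak p_j$ of simple $R^\phi_j$-modules, let $l_j(f)$ be the number of composition factors of $R^\phi_j/fR^\phi_j$ in this class. Since $\mu$ and the slope are constant on classes, there is a class $\mathfrak p_{j_0}$ of slope $s$ and positive $\mu$ with $l_{j_0}(F_1)<l_{j_0}(F_2)$.

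For $j\ge j_0$ let $\mathfrak p_{j+1}$ be the class of a composition factor of a module induced from $\mathfrak p_j$. By Lemma 8, only members of $\mathfrak p_j$ give rise to factors in $\mathfrak p_{j+1}$. So $l_{j+1}=e_jl_j$ on $R^\phi_j$, with an integer $e_j\ge1$. The same lemma bounds the products $e_{j_0}\cdots e_j$. Thus $e_j=1$ for large $j$, and $l=\lim l_j$ defines an $H$-invariant homomorphism $K^\times\to\Z$ with
$$
l(F_1)<l(F_2).\eqno(4.4)
$$

We claim that for nonzero $f\in R$
$$
l(f)>0\quad\Longrightarrow\quad\mu^s(f)>0 .\eqno(4.5)
$$
Indeed, if $l(f)>0$, then some subquotient $M_1$ of $R/fR$ has $M_1^\phi\cong S\otimes R^\phi$ with $S\in\mathfrak p_j$ for some $j$. This is also the localization of a $\phi$-finite pure module $M_2$ of slope $s$ with $\mu(M_2)>0$. By Lemma 7, $M_1$ and $M_2$ have a common subquotient $M$ with $\mu(M)=\mu(M_2)$. Lemma 9 now gives (4.5).

The set $U=\{f\in R^\phi\setminus\{0\}:l(f)=0\}$ is a right Ore set. To see this, take $u\in U$, $b\in R^\phi$ and a large $j$. The right ideal $\{y\in R^\phi_j:by\in uR^\phi_j\}$ equals $u'R^\phi_j$ for some $u'\ne0$, and $R^\phi_j/u'R^\phi_j$ embeds in $R^\phi_j/uR^\phi_j$. So $l(u')=0$.

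Put $O=R^\phi U^{-1}$. This ring is $H$-invariant and right B\'ezout, $l$ is nonnegative on it, and its units are its elements with $l=0$. Hence an element of least $l$ in a right ideal generates it. Every nonzero element is a product of units and elements with $l=1$, so $l(f)$ is the length of $O/fO$. Thus (O1) and (O2) hold.

By (4.3) and (4.5), for each nonzero $f\in R$ we have $f^g\in U$ for all but finitely many $g\in G/H$. Let $r'\in\D^\times$. If $gCg^{-1}$ is not active for $r'$, then $r'[g]\in\D(C')^\times$ is a unit of $O$. The other values $r'[g]$ are the $G$-conjugates of finitely many fractions of elements of $R$, by (4.1). So (O3) holds.

Finally, (4.5) shows that $l(f_i^g)=0$ for the cosets not represented in $G_1$. Therefore
$$
\ind r=\sum_{g\in G/H}l(x^g)=l(F_1)-l(F_2)<0
$$
by (4.4). This contradicts Theorem 2.

\medskip
{\bf Example 1.} The sum over a conjugacy class cannot be replaced by its individual terms. Let $X=\Z\wr\Z$, with base generators $x_i$ ordered so that $x_{i+1}$ exceeds all powers of $x_i$. Put $C_i=\langle x_k:k\le i\rangle$. The element $r=(1-2x_0)(1-2x_1)^{-1}$ is a commutator in $\D^\times$, so it represents the determinant of the identity matrix. Its nonzero defects are $\mu_{C_0}(r)=\log2$ and $\mu_{C_1}(r)=-\log2$.

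\sect{\S 5. Szeg\H o constants and the determinant conjecture}

We can now prove the main result.

\st{Theorem 4} \emph{Let $X$ be an ordered group and let $A\in M_n(\C X)$ be injective on $\ell^2(X)^n$. Then}
$$
\Delta(A)\ge|c(\det A)|>0 .
$$
\emph{If $A\in M_n(\Z X)$, then $c(\det A)$ is a nonzero integer, and so $\Delta(A)\ge1$.}

Proof. Apply (2.2) to $r=\det A$ and group the jumps into conjugacy classes. By Theorem 3 each class makes a nonnegative contribution, which proves the inequality.

For the second assertion, note that the proof of Lemma 3 applies word for word with $C=\{e\}$, $H=X$, $K=\Q$ and $O=\Z$. It brings $A$ to triangular form over the ring of series with integer coefficients. Each operation changes $c\circ\det$ at most by a sign. Hence $c(\det A)$ is a product of nonzero integers.

\medskip
For a rectangular matrix $A$ over $\M$ let $s_t(A)$, $t>0$, be its generalized singular values with respect to $\tau\otimes{\rm Tr}$, and let $k$ be its von Neumann rank. The determinant in L\"uck's conjecture is
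$$
\Delta^+(A)=\exp\int_0^k\log s_t(A)\,dt .
$$

\st{Corollary 1} \emph{Every bi-orderable group $X$ satisfies the determinant conjecture: $\Delta^+(A)\ge1$ for every rectangular matrix $A$ over $\Z X$.}

Proof. The matrix involves only a finitely generated subgroup, so we may assume that $X$ is countable. By (I), $k$ is the rank of $A$ over $\D$. The case $k=0$ is trivial. Otherwise $A$ has an injective $k\times k$ submatrix $a$. Since $a$ is a compression of $A$, we have $s_t(a)\le s_t(A)$. Thus $\Delta^+(A)\ge\Delta(a)\ge1$.

\st{Corollary 2} \emph{Let a group $\Gamma$ have a bi-orderable normal subgroup with amenable quotient. Then $\Gamma$ satisfies the determinant conjecture. In particular, the Fuglede--Kadison determinant is trivial on the Whitehead group of $\Gamma$.}

Proof. The conjecture passes to extensions with amenable quotient \cite{Sch}. If $A\in GL_n(\Z\Gamma)$, then $\Delta(A)$ and $\Delta(A^{-1})$ are both at least $1$, so both equal $1$.

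\medskip
By \cite[Chapter 13]{Luck}, it follows that the $L^2$-torsion is defined for every $L^2$-acyclic finite free $\Gamma$-CW complex over such a group, and that it is a homotopy invariant.

We return to Toeplitz operators. Let $H^\infty$ be the algebra of elements of $M_n(\M)$ with Fourier coefficients supported in $X_+$. An element $h\in H^\infty$ is \emph{outer} if $T_h$ has dense range.

\st{Corollary 3} \emph{Let $B\in M_n(\C X)$ be nonnegative and injective. Then $T_B=T_h^*T_h$ for an outer $h\in H^\infty$, and}
$$
|\det\widehat h(e)|^2=\Delta(B)\ge|c(\det B)| .
$$
\emph{If $B$ has integer coefficients, this Szeg\H o constant is at least $1$.}

Proof. By the noncommutative Riesz--Szeg\H o theorem \cite{BL}, a nonnegative $B\in M_n(\M)$ with $\Delta(B)>0$ equals $h^*h$ for an outer $h\in H^\infty$ with $\Delta(h)=|\det\widehat h(e)|$. The subspace $\ell^2(X_+)^n$ is invariant under $h$, so $T_B=T_h^*T_h$. It remains to apply Theorem 4.

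\medskip
{\bf Example 2.} Consider the group of increasing piecewise linear homeomorphisms of $[0,1]$. Call $f\ne e$ positive if its right derivative exceeds $1$ at the right end of the largest interval $[0,a]$ that it fixes pointwise. This defines a two-sided invariant order. Hence the determinant conjecture holds for this group and for all its subgroups, in particular for Thompson's group $F$.

\medskip
REMARK 2. For an order that is invariant on one side only, the lowest coefficient is not multiplicative, and $c(\det A)$ is not defined. The determinant conjecture for general left-orderable or locally indicable groups is not settled by this method.

\end{document}
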